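\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\pa}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\vep}{\varepsilon}
\newcommand{\Fi}{\mathbf{1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\tb}{t_{\mathbf b}}
\newcommand{\xb}{x_{\mathbf b}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator*{\esssup}{ess\,sup}
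\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Large steady states and exponential relaxation]{Steady states of arbitrary amplitude and exponential relaxation of rarefied gas with non-isothermal boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the angular cutoff Boltzmann equation in a bounded domain of $\R^3$ with diffuse reflection. For any wall temperature bounded above and below, we construct positive steady solutions with any prescribed weighted $L^\infty$ norm. No smallness is assumed, and all hard and soft potentials are covered. The main ingredient is an estimate of Harnack type, which rules out concentration at zero velocity. For soft potentials and bounded total mass, we then show that the steady state of given mass is locally unique and exponentially stable whenever the product of the mass and the oscillation of the wall temperature is small. The rate is of the order of the mass, which is optimal, and polynomial velocity weights suffice. The perturbation may have arbitrarily large amplitude if it is small in $L^1$. This improves the sub-exponential rate of Duan, Huang, Wang and Zhang, and removes their restriction on the amplitude. Existence for every prescribed mass and every wall temperature remains open.
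\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Boltzmann equation}
Throughout, $\Omega\subset\R^3$ is a bounded connected open set with $C^2$ boundary. It need not be convex. The distribution $F(t,x,v)\ge0$ of a dilute gas in $\Omega$ obeys
\begin{equation}\label{BE}
\pa_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0 .
\end{equation}
Here $Q(f,g)=Q^+(f,g)-R(f)g$, where
\[
Q^+(f,g)(v)=\int_{\R^3}\int_{\Sp^2}B\,f(u')g(v')\dd\omega\dd u,\qquad
R(f)(v)=\int_{\R^3}\int_{\Sp^2}B\,f(u)\dd\omega\dd u,
\]
and $v'=v-[(v-u)\cdot\omega]\omega$, $u'=u+[(v-u)\cdot\omega]\omega$. With $\phi$ the angle between $\omega$ and $v-u$, we take
\begin{equation}\label{kernel}
B=|v-u|^\ka b(\phi),\qquad -3<\ka\le1,\qquad 0\le b(\phi)\le C|\cos\phi|,\qquad \int_{\Sp^2}b\dd\omega>0 .
\end{equation}

\subsection{Diffuse reflection boundary condition}
Let $n(x)$ be the outer unit normal, and let $\gamma_\pm=\{(x,v)\in\pa\Omega\times\R^3:\pm n(x)\cdot v>0\}$. The wall re-emits the gas according to
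\begin{equation}\label{BC}
F|_{\gamma_-}=\mu_{\theta(x)}(v)\,\CJ[F],
\end{equation}
where
\[
\CJ[F]=\int_{n(x)\cdot v>0}F\,\{n(x)\cdot v\}\dd v,\qquad
\mu_\theta(v)=\frac1{2\pi\theta^2}e^{-\frac{|v|^2}{2\theta}} .
\]
We fix arbitrary numbers $0<\theta_-\le\theta_+<\infty$. The wall temperature is any measurable function $\theta:\pa\Omega\to[\theta_-,\theta_+]$, and its oscillation is
\[
\delta=\esssup\theta-\essinf\theta .
\]

\subsection{Main results}
We use the weight
\begin{equation}\label{weight}
w(v)=\br v^\beta e^{\varpi|v|^\zeta+a|v|^2},\qquad \beta>3,\quad \varpi\ge0,\quad 0<\zeta<2,\quad 0\le a<\frac1{2\theta_+},
\end{equation}
where $\br v=(1+|v|^2)^{1/2}$. We require $\beta>4$ if $\varpi=a=0$, and $a>0$ if $\ka=1$. Put
\[
\|f\|=\|wf\|_{L^\infty(\Omega\times\R^3)},\qquad X=\{f:\|f\|<\infty\},\qquad \m(f)=\int_\Omega\int_{\R^3}f\dd v\dd x .
\]
We call $\|f\|$ the amplitude and $\m(f)$ the mass. Note that the weight acts on the distribution itself, with no factor $\mu^{-1/2}$. Equations are understood in the mild sense, that is, along almost every characteristic. A \emph{steady solution} is a nonnegative $F\in X$ such that
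\begin{equation}\label{steady}
v\cdot\nabla_xF=Q(F,F),\qquad F|_{\gamma_-}=\mu_\theta\,\CJ[F].
\end{equation}

Our first result involves no small parameter.

\begin{theorem}\label{thm1}
Let $-3<\ka\le1$ and $0<A<\infty$.
\begin{itemize}
\item[(a)] For every wall temperature $\theta$ there is a steady solution $F_*>0$ with $\|F_*\|=A$. More generally, for every $M\in(0,\infty]$ there is a steady solution $F_*>0$ with
\begin{equation}\label{normal}
\max\Big\{\frac{\|F_*\|}{A},\ \frac{\m(F_*)}{M}\Big\}=1 .
\end{equation}
\item[(b)] There is $C_A\ge1$, independent of $\theta$, such that every steady solution with $\|F\|\le A$ satisfies
\begin{equation}\label{harnack}
\|F\|\le C_A\,\m(F),\qquad R(F)\ge\frac{\m(F)}{C_A}\quad\text{on }\Omega\times\{|v|\le1\}.
\end{equation}
\end{itemize}
\end{theorem}

The other two results concern the dynamics for $-3<\ka\le0$. In this range, solutions of \eqref{BE}, \eqref{BC} are unique in $L^\infty_{\rm loc}([0,\infty);X)$; see Lemma \ref{lem.local}. We say that a steady solution $F_*$ is \emph{stable with rate} $\la>0$ if there are $\vep_0,C_0>0$ with the following property. Every $F_0\ge0$ with $\m(F_0)=\m(F_*)$ and $\|F_0-F_*\|\le\vep_0$ generates a global solution $F\ge0$, and
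\begin{equation}\label{decay}
\|F(t)-F_*\|\le C_0e^{-\la t}\|F_0-F_*\|,\qquad t\ge0 .
\end{equation}
For a constant $\theta_0$, let $\mu_{M,\theta_0}=M\mu_{\theta_0}/\m(\mu_{\theta_0})$ be the Maxwellian of mass $M$.

\begin{theorem}\label{thm2}
Let $-3<\ka\le0$, $M_1>0$ and $A>\max_{\theta_-\le\theta_0\le\theta_+}\|\mu_{M_1,\theta_0}\|$. There are $\delta_0,c_0>0$ such that, if
\begin{equation}\label{product}
0<M\le M_1\quad\text{and}\quad M\delta\le\delta_0,
\end{equation}
then there is exactly one steady solution $F_*$ with $\m(F_*)=M$ and $\|F_*\|\le A$, and it is stable with rate $c_0M$.

If $M$ is restricted to a compact subset of $(0,M_1]$, then, after decreasing $\delta_0$ and $c_0$, the constants $\vep_0$ and $C_0$ are independent of $M$ and $\theta$.
\end{theorem}

\begin{theorem}\label{thm3}
Let $-3<\ka\le0$, and let $F_*\ne0$ be a steady solution which is stable with rate $\la$, such as the one in Theorem \ref{thm2}. For every $A_1>0$ there are $\vep_1,C_1>0$ with the following property. If
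\[
F_0\ge0,\qquad \m(F_0)=\m(F_*),\qquad \|F_0-F_*\|\le A_1,\qquad \|F_0-F_*\|_{L^1}\le\vep_1,
\]
then \eqref{BE}, \eqref{BC} has a global solution $F\ge0$, and
\[
\|F(t)-F_*\|\le C_1e^{-\la t}\|F_0-F_*\|,\qquad t\ge0 .
\]
\end{theorem}

\begin{remark}
The following comments describe the scope of these theorems.
\begin{itemize}
\item[(a)] The rate in Theorem \ref{thm2} is optimal up to a constant factor: $F_*$ is not stable with any rate larger than $CM$. See Proposition \ref{prop.sharp}.
\item[(b)] Condition \eqref{product} covers a nearly isothermal wall at any given mass. It also covers an arbitrary wall temperature at small mass.
\item[(c)] For a purely polynomial weight, the condition $\beta>4$ is necessary for the flux $\CJ$ to be finite on functions bounded by $1/w$.
\item[(d)] Given the bound $A_1$, smallness in any $L^p$, $p\ge1$, implies smallness in $L^1$.
\item[(e)] We do \emph{not} prove that every mass is attained for every $\theta$. By \eqref{normal}, for each $M$ either there is a steady solution of mass $M$, or there are steady solutions of smaller mass with every amplitude. Excluding the second case would require an a priori bound of the amplitude by the mass alone, which we do not have. Outside \eqref{product} we claim neither uniqueness nor stability.
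\end{itemize}
\end{remark}

\subsection{Comments and literature}
The closest earlier work is that of Duan, Huang, Wang and Zhang \cite{DHWZ}. For $-3<\ka<0$, a given mass and $\delta\ll1$, they construct a steady solution near a Maxwellian. They prove convergence to it at the rate $\exp(-\la t^{\alpha})$ with an explicit $\alpha<1$, in weights which are instances of \eqref{weight} with $a\ge1/4$. Large perturbations are allowed only up to the amplitude $C|\log\delta|$, and the remark after their Theorem 1.3 leaves the removal of this condition open. In their regime our $F_*$ is their solution, by uniqueness. Theorems \ref{thm2} and \ref{thm3} give $\alpha=1$, remove the restriction on the amplitude, and dispense with Gaussian tails. We do not revisit their continuity statements.

\medskip
\noindent(a) {\it Non-isothermal boundary.}
The existence theory for \eqref{steady} in three-dimensional domains that we know of is perturbative. Guiraud \cite{Gui} and Esposito, Guo, Kim and Marra \cite{EGKM} treat small temperature variations. So do the recent papers of Medina \cite{Med} on Maxwell reflection and of Chang and Zhong \cite{CZ} on Couette flow. Solvability of stationary problems at large Knudsen number, which corresponds to small mass, goes back to Maslova \cite{Mas}. Stability in that regime is proved by Kuo, Liu and Tsai \cite{KLT} and Kuo \cite{Kuo} for small temperature variations.

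For large data, Arkeryd and Nouri obtain $L^1$ solutions in a slab \cite{AN00}. In higher dimension they do so for given inflow and a kernel truncated at small velocities \cite{AN02}. Panferov \cite{Pan} treats the Povzner equation. To our knowledge, Theorem \ref{thm1} is the first existence result for \eqref{steady} in a general three-dimensional domain with neither a smallness assumption nor a modified collision operator.

\medskip
\noindent(b) {\it Soft potentials.}
On the torus the known decay is sub-exponential \cite{Caf,SG}. Liu and Yang \cite{LY} obtain such rates for an isothermal wall. Deng and Duan \cite{DD} showed that an inflow boundary restores the spectral gap. Exponential decay of this origin was then proved by Deng \cite{De} for the non-cutoff equation near a Maxwellian. Kim and Seo \cite{KS} proved it for the Landau equation with a nearly isothermal diffuse wall. We rely on the same mechanism, namely that fast particles reach the wall quickly. For polynomial weights, see Briant \cite{Br} for hard potentials, and \cite{CZ}, where algebraic decay is obtained for soft potentials in a periodic channel.

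\medskip
\noindent(c) {\it Large perturbations.}
Data of large amplitude which are small in an integral norm were treated near a Maxwellian in \cite{DHWY}, and by Duan and Wang \cite{DW} for an isothermal wall. Like these works, we use the iteration of Vidav \cite{Vi} and Guo \cite{Guo} to pass from integral norms to $L^\infty$. Like \cite{CZ}, we work with an equation for the wall flux instead of stochastic cycles.

\subsection{Strategy of the proof}
(a) For Theorem \ref{thm1} we prescribe the amplitude instead of estimating it. We look for a positive eigenvector, on a sphere, of the map defined by the mild formulation. This is in the spirit of Krasnosel'skii \cite{Kr}. Conservation of mass forces the eigenvalue to be $1$. We obtain compactness only after five iterations of the map, so we use nested convex hulls, as in Sadovskii \cite{Sa}.

The construction needs a small artificial damping. When the damping is removed, the solution could collapse onto $v=0$ while keeping its amplitude. This is a real issue for $\ka\le-2$, because a bounded distribution living at speeds of order $r$ has collision rate $r^{3+\ka}$, which is at least its transport rate $r$. We split $F$ into a part comparable to the wall flux and a nonnegative remainder. We test the equation of the remainder with $(1-|v|^2/r^2)_+$. Collisions between slow particles conserve this function, while collisions with particles from the wall dissipate it. This forces the remainder to vanish.

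(b) For Theorem \ref{thm2}, a particle either has speed at most $1$ and collides at a positive rate, or reaches the wall within a bounded time. Hence the linearized semigroup is the sum of an exponentially small operator and a compact one. It remains to exclude eigenvalues. In both regimes of \eqref{product} this reduces to a scalar integral equation on $\pa\Omega$.

(c) For Theorem \ref{thm3}, the freely transported part of the perturbation is controlled by $A_1$ alone. The rest has uniformly small density when the perturbation is small in $L^1$. No term is absorbed by using the size of $\delta$.

\subsection{Plan of the paper}
Section 2 collects estimates for collisions, transport and the wall. Sections 3, 4 and 5 contain the proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}, respectively. The appendix contains a compactness lemma and the local-in-time theory.

\subsection{Notations}
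We write $W=1/w$ and $d=\operatorname{diam}\Omega$. The norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are unweighted and taken in all the variables of the function. The symbol $\iint$ denotes integration over $\Omega\times\R^3$. We set
\[
\varrho[f]=\int_{\R^3}|f|\dd v,\qquad [h]=\esssup_{v\in\R^3}\frac{w|h|}{\br v};
\]
these are functions of $x$, or of $(t,x)$. Constants $C,c>0$ may depend on $\Omega,B,w,\theta_\pm$, but not otherwise on $\theta$ unless this is indicated. An inequality containing $\eta$ and $C_\eta$ holds for every $\eta>0$. By \eqref{weight},
\begin{equation}\label{wprop}
\int_{\R^3}\br vW\dd v<\infty,\qquad \mu_\theta\le CW,\qquad |\mu_\theta-\mu_{\bar\theta}|\le C|\theta-\bar\theta|\,W .
\end{equation}

\section{Preliminaries}

\subsection{Estimates on collision operators}
We shall often use the identity
\begin{equation}\label{masscons}
\int_{\R^3}Q^+(f,g)\dd v=\int_{\R^3}R(f)g\dd v=\int_{\R^3}R(g)f\dd v .
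\end{equation}

\begin{lemma}\label{lem.coll}
Let $\sigma=(3-\ka)/2\in[1,3)$. For $f,g\in X$,
\begin{gather}
|Q^+(f,g)|+|Q^+(g,f)|\le C\|g\|\int_{\R^3}|v-u|^{-\sigma}|f(u)|\dd u,\label{c1}\\
w|Q^+(f,g)|\le C\br v^\ka\|f\|\,\|g\|,\qquad |R(f)|\le C\br v^\ka\|f\|,\label{c2}\\
[Q^+(f,g)]+[Q^+(g,f)]+\|g\|\frac{|R(f)|}{\br v}\le\|g\|\big(\eta\|f\|+C_\eta\varrho[f]\big).\label{c3}
\end{gather}
Estimate \eqref{c2} holds with the same constant if $w$ is multiplied by $e^{a'\min\{|v|^2,N\}}$, for any $a',N\ge0$.
\end{lemma}

\begin{proof}
We may assume $f,g\ge0$ and $b=|\cos\phi|$. Then the direction of $v'-u'$ is uniformly distributed, so the collision measure is invariant under the exchange of $v'$ and $u'$. Carleman's representation, with $y=v'-v$ and $z=u'-v$, gives
\begin{align}
Q^+(g,f)(v)&=2\int_{\R^3}\frac{f(v+y)}{|y|}\int_{z\perp y}(|y|^2+|z|^2)^{\frac{\ka-1}2}g(v+z)\dd z\dd y\notag\\
&\le2\int_{\R^3}|y|^{-\sigma}f(v+y)\int_{z\perp y}|z|^{1-\sigma}g(v+z)\dd z\dd y .\label{carl}
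\end{align}
Since $-2<1-\sigma\le0$, the inner integral is at most $C\|g\|$. This proves \eqref{c1}.

The exponent in $w$ is a nondecreasing subadditive function of $|v|^2$, and so is $a'\min\{|v|^2,N\}$. Conservation of energy therefore gives
\begin{equation}\label{wsub}
w(v)W(v')W(u')\le e^{-a|u|^2}\Big(\frac{\br v}{\br{v'}\br{u'}}\Big)^\beta\le e^{-a|u|^2}.
\end{equation}
To estimate $wQ^+(W,W)$ we may restrict, by symmetry, to $|u'|\ge|v'|$. There $\br v\le\sqrt2\br{u'}$. The two integrals in \eqref{carl} are then bounded by
\[
\int_{z\perp y}|z|^{1-\sigma}\min\Big\{1,\frac{\br v^\beta}{\br{v+z}^\beta}\Big\}\dd z\le C\br v^{3-\sigma},\qquad
\int_{\R^3}\frac{\dd y}{|y|^{\sigma}\br{v+y}^{\beta}}\le C\br v^{-\sigma}.
\]
As $3-2\sigma=\ka$, this proves the first part of \eqref{c2}. The second part is elementary.

Next, $wQ^+(W,W)=o(\br v)$ as $|v|\to\infty$. For $\ka<1$ this follows from \eqref{c2}. For $\ka=1$ we have $a>0$, and it follows from \eqref{wsub} by dominated convergence. Indeed, by rotation invariance we may fix the direction of $v$; then $|v'|$ and $|u'|$ both grow like $|v|$, for almost every $(u,\omega)$. This gives \eqref{c3} for the gain terms at large $|v|$. For bounded $|v|$ we use \eqref{c1}, whose integral is at most $Cr^{3-\sigma}\|f\|+r^{-\sigma}\varrho[f]$ for every $r>0$. The bound for $R(f)$ is obtained in the same way, by separating small $|v-u|$ if $\ka<0$ and large $|u|$ if $\ka\ge0$.
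\end{proof}

We also need the smoothing property of the gain term, discovered by Lions \cite{Li}, in the form given by Bouchut and Desvillettes \cite{BD}. For a kernel $b_1(|v-u|)b(\phi)$ with $b_1$ bounded and $0\le b\le C|\cos\phi|$, their estimate for separated variables states that
\begin{equation}\label{BD}
\|Q^+(g,g)\|_{\dot H^1(\R^3)}\le C\|\br v g\|_{L^2(\R^3)}^2 .
\end{equation}

\begin{lemma}\label{lem.vcomp}
Let $A,N>0$. As $g(v)$ ranges over the functions with $|g|\le AW$, the functions $Q^+(g,g)$ and $R(g)$ range over a relatively compact subset of $L^2(\{|v|\le N\})$.
\end{lemma}

\begin{proof}
Replace $g$ by $g\Fi_{\{|v|\le L\}}$ and $|v-u|^\ka$ by $|v-u|^\ka\Fi_{\{1/L\le|v-u|\le2L\}}$. After this truncation $R$ is a Hilbert--Schmidt operator, and $Q^+(g,g)$ is bounded in $H^1(\{|v|<N\})$ by \eqref{BD} and \eqref{c2}. The truncation errors are uniformly bounded on $\{|v|\le N\}$ by \eqref{c2}. They tend to zero in $L^1(\{|v|\le N\})$ as $L\to\infty$, uniformly in $g$; for $Q^+$ use \eqref{masscons}. Hence they also do so in $L^2$.
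\end{proof}

\subsection{Estimates on the transport operator}
For $x\in\bar\Omega$ and $v\ne0$, let
\[
\tb=\sup\{s\ge0:x-\tau v\in\Omega\text{ for }0<\tau<s\}\le\frac d{|v|},\qquad \xb=x-\tb v .
\]
With ${\rm d}\gamma=|n\cdot v|\dd S\dd v$, we have the classical formula
\begin{equation}\label{santalo}
\iint f=\int_{\gamma_+}\int_0^{\tb}f(x-sv,v)\dd s\dd\gamma,
\end{equation}
and its analogue on $\gamma_-$. Given a possibly complex function $\nu(x,v)$, put $E(s)=\exp\{-\int_0^s\nu(x-\tau v,v)\dd\tau\}$ and
\[
\CB_\nu j=E(\tb)\,j(\xb)\,\mu_{\theta(\xb)}(v),\qquad
\CT_\nu h=\int_0^{\tb}E(s)\,h(x-sv,v)\dd s .
\]
Then $f=\CB_\nu j+\CT_\nu h$ is the solution of $v\cdot\nabla_xf+\nu f=h$ with $f|_{\gamma_-}=j\mu_\theta$. It is continuous along characteristics, so its traces inherit its pointwise bounds. When the terms are integrable, it satisfies the mass balance
\begin{equation}\label{green}
\int_{\pa\Omega}\CJ[f]+\iint\nu f=\int_{\pa\Omega}j+\iint h .
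\end{equation}

\begin{lemma}\label{lem.tr}
Let $\re\nu\ge0$ and $f=\CB_\nu j+\CT_\nu h$. Then
\begin{align}
\|\CJ[|f|]\|_\infty&\le C\|j\|_1+\eta\|[h]\|_\infty+C_\eta\|[h]\|_1,\label{t1}\\
\|\varrho[f]\|_\infty&\le C\|j\|_\infty+\eta\|[h]\|_\infty+C_\eta\|[h]\|_1 .\label{t2}
\end{align}
If instead $\re\nu\ge\nu_0>0$ for $|v|\le1$ and $\re\nu\ge-1$ for $|v|>1$, then
\begin{equation}\label{t3}
\|f\|\le C\|j\|_\infty+C(1+\nu_0^{-1})\|[h]\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $\la$ be a constant with $\re\la\ge0$. Polar coordinates in $v$ and the change of variables from $v/|v|$ to $y=\xb$ give
\begin{equation}\label{Pla}
P_\la j(x):=\CJ[\CB_\la j](x)=\int_{\pa\Omega}p(x,y)\,\psi\Big(\frac{\la|x-y|}{\sqrt{\theta(y)}}\Big)j(y)\dd S_y .
\end{equation}
Here
\[
\psi(z)=\frac12\int_0^\infty e^{-z/r}r^3e^{-r^2/2}\dd r,\qquad
p(x,y)=\frac{|n(x)\cdot(x-y)|\,|n(y)\cdot(x-y)|}{\pi|x-y|^4}
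\]
if the open segment $(x,y)$ lies in $\Omega$, and $p(x,y)=0$ otherwise. We have $\psi(0)=1$ and $\int p(x,y)\dd S_y=1$. Since $\pa\Omega$ is $C^2$, the kernel $p$ is bounded. This gives the term $C\|j\|_1$ in \eqref{t1}. The terms $C\|j\|_\infty$ come from \eqref{wprop}.

For $x\in\bar\Omega$, polar coordinates and \eqref{wprop} yield
\[
\int_{\R^3}\br v|\CT_\nu h|\dd v\le\int_{\R^3}\br v^2W\int_0^{\tb}[h](x-sv)\dd s\dd v\le C\int_\Omega\frac{[h](y)}{|x-y|^2}\dd y .
\]
Separating small $|x-y|$ gives \eqref{t1} and \eqref{t2}. For \eqref{t3}, use $|E(s)|\le e^{-\nu_0s}$ if $|v|\le1$. If $|v|>1$, use $|E(s)|\le e^d$ and $\br v\tb\le2d$.
\end{proof}

\subsection{The flux equation on the wall}
The operator $P=P_0$ does not depend on $\theta$.

\begin{lemma}\label{lem.wall}
There are an integer $k$ and $c>0$ such that
\begin{equation}\label{doeblin}
\sum_{i=1}^kP^ij\ge c\int_{\pa\Omega}j\qquad\text{for all }j\ge0 .
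\end{equation}
Moreover, uniformly for $\re\la\ge0$ and complex $j\in L^\infty(\pa\Omega)$,
\begin{equation}\label{resolv}
\|j\|_\infty\le C\big(\|j-P_\la j\|_\infty+|\m(\CB_\la j)|\big).
\end{equation}
\end{lemma}

\begin{proof}
Call a pair $x,y\in\pa\Omega$ good if the open segment $(x,y)$ lies in $\Omega$ and is transversal to $\pa\Omega$ at both ends. The good pairs form an open symmetric set, on which $p$ is continuous and positive. By Sard's theorem, applied to the radial projection from $x$, every $x$ belongs to a good pair. Being joined by a chain of good pairs is therefore an equivalence relation with open classes.

Suppose there is more than one class. Then $\pa\Omega$ splits into disjoint nonempty compact sets $\Gamma_1,\Gamma_2$ with no good pair between them. Since $\Omega$ is connected, some point of $\Omega$ is equidistant from $\Gamma_1$ and $\Gamma_2$. The largest ball in $\Omega$ centered there touches both sets, and two such contact points form a good pair. This is a contradiction. Hence near each point of $\pa\Omega\times\pa\Omega$ the kernel of some $P^i$ is bounded below, and \eqref{doeblin} follows by compactness.

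By \eqref{doeblin}, the Markov operator $k^{-1}\sum_{i=1}^kP^i$ strictly contracts oscillations. So for every $j$ there is a constant $\bar j$ with
\begin{equation}\label{osc}
\|j-\bar j\|_\infty\le C\|j-Pj\|_\infty .
\end{equation}
Since $|e^{-\la\tb}-1|\le d|\la|/|v|$, we have
\[
\|P_\la j-Pj\|_\infty+|\m(\CB_\la j-\CB_0j)|\le C|\la|\,\|j\|_\infty .
\]
Also $\m(\CB_01)\ge c$. These facts prove \eqref{resolv} for $|\la|\le\la_1$, with some $\la_1>0$.

In the half-plane $\re z\ge0$, the function $\psi$ is continuous, tends to $0$ at infinity, and satisfies $|\psi(z)|<1$ for $z\ne0$. Since $p$ is bounded, there is $r>0$ such that $\int_{|x-y|\ge r}p(x,y)\dd S_y\ge1/2$ for all $x$. By \eqref{Pla}, $P_\la$ has norm at most $1-c$ on $L^\infty$ for $|\la|\ge\la_1$. This completes the proof.
\end{proof}

\section{Steady problem}

In this section $-3<\ka\le1$. For $0\le\vep\le1$ we consider
\begin{equation}\label{approx}
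v\cdot\nabla_xF+\vep F=Q(F,F),\qquad F|_{\gamma_-}=j\mu_\theta,\qquad j=\CJ[F]+\frac{\vep\,\m(F)}{|\pa\Omega|}.
\end{equation}
Thus the mass absorbed in the interior is returned through the wall. The case $\vep=0$ is \eqref{steady}.

\subsection{A priori estimate}

\begin{lemma}\label{lem.harnack}
Estimate \eqref{harnack} holds for every solution $F\ge0$ of \eqref{approx} with $\|F\|\le A$. The constant $C_A$ is independent of $\vep\in[0,1]$ and $\theta$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $A$. Put
\[
J=\int_{\pa\Omega}j=\int_{\pa\Omega}\CJ[F]+\vep\,\m(F),\qquad \nu=\vep+R(F),\qquad \CB=\CB_\nu,\qquad \CT=\CT_\nu .
\]
Then $F=\CB j+\CT Q^+(F,F)$ and $0\le\nu\le C\br v$. Consequently
\begin{equation}\label{atten}
E(s)\ge e^{-C/r}\qquad\text{for }s\le\tb,\quad |v|\ge r,\quad 0<r\le1 .
\end{equation}

\noindent{\it Step 1. Lower bounds.}
Keeping only the velocities $|v|\ge1$, we get $j\ge\CJ[\CB j]\ge cPj$ from \eqref{atten}. Iterating and using \eqref{doeblin}, we find $j\ge cJ$. Hence $F\ge\CB j\ge cJ$ for $2\le|v|\le3$, and
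\begin{equation}\label{lower}
j\ge cJ,\qquad \m(F)\ge cJ,\qquad R(F)\ge c_1J\quad\text{for }|v|\le1 .
\end{equation}
It is therefore enough to prove $\|F\|\le CJ$. Since $\|F\|\le A$, we may assume that $J$ is small.

\medskip
\noindent{\it Step 2. The collision frequency is small.}
Suppose $g\ge0$ and $v\cdot\nabla_xg+\nu g\ge0$. By \eqref{atten}, $g(x-sv,v)\le e^{C/r}g(x,v)$ for $(x,v)\in\gamma_+$, $s\le\tb$ and $|v|\ge r$. So \eqref{santalo} gives
\begin{equation}\label{exit}
\iint\Fi_{\{|v|\ge r\}}\br v\,g\le C_r\int_{\pa\Omega}\CJ[g].
\end{equation}
Estimates of this kind are used in \cite{AN02}. Taking $g=F$, we obtain $\m(F)\le Cr^3+C_rJ$. In particular $F=0$ if $J=0$, so we assume $J>0$.

Let $o(1)$ denote a quantity tending to zero with $J$, uniformly in $F,\vep,\theta$. We have just shown $\|F\|_1=o(1)$. By \eqref{c3}, the function $[Q^+(F,F)]$ is bounded, and it is $o(1)$ in $L^1$. Then \eqref{t1} gives $\|j\|_\infty=o(1)$, and \eqref{t2} gives $\|\varrho[F]\|_\infty=o(1)$. By \eqref{c3} again,
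\begin{equation}\label{Rsmall}
R(F)\le o(1)\br v .
\end{equation}

\noindent{\it Step 3. The regular part of $F$.}
Let $K_1=\|p\|_\infty+|\pa\Omega|^{-1}+1$ and $\tilde j=\min\{j,K_1J\}$. Fix $K_2$ such that $w\,\CB\tilde j\le K_2J$. Define
\[
G^0=0,\qquad G^{i+1}=\CB\tilde j+\CT Q^+(G^i,G^i).
\]
This sequence increases and is bounded by $F$. Its limit satisfies
\[
0\le G\le F,\qquad G=\CB\tilde j+\CT Q^+(G,G).
\]
We claim that, for suitable constants $L$ and $r_0\le1$, and for $J$ small,
\begin{equation}\label{barrier}
wG^i\le J\big(2K_2+L\Fi_{\{|v|\le r_0\}}\big)\qquad\text{for all }i .
\end{equation}
Assume \eqref{barrier} for some $i$. By \eqref{c2} and \eqref{c3},
\[
[Q^+(G^i,G^i)]\le J^2\big\{CK_2^2+C(K_2+L)L(\eta+C_\eta r_0^3)\big\}.
\]
Put $K_3=CK_2^2+1$ and $L=2K_3/c_1$. Choose $\eta$, and then $r_0$, so that the right-hand side is at most $K_3J^2$. For $|v|\le r_0$, \eqref{lower} gives
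\[
w\,\CT Q^+(G^i,G^i)\le\frac{2K_3J^2}{c_1J}=LJ .
\]
For $|v|>r_0$, the same quantity is at most $2dK_3J^2/r_0\le K_2J$ if $J$ is small. This proves \eqref{barrier}.

Since $G\ge\CB\tilde j$ and $\tilde j\ge cJ$, the lower bound of Step 1 applies to $G$. Using also \eqref{t1}, we have for small $J$
\begin{equation}\label{Gbounds}
\|G\|\le CJ,\qquad R(G)\ge cJ\ \text{ for }|v|\le1,\qquad \CJ[\CT Q^+(G,G)]\le CJ^2\le J .
\end{equation}
It remains to show that $H=F-G\ge0$ vanishes.

\medskip
\noindent{\it Step 4. The remainder consists almost entirely of slow particles.}
Write $H=H_0+H_1$, where
\[
H_0=\CB(j-\tilde j),\qquad H_1=\CT\big(Q^+(H,H)+Q^+(G,H)+Q^+(H,G)\big).
\]
Put
\[
N=\iint\br vH,\qquad I=\int_{\pa\Omega}\CJ[H_1].
\]
We have $\CJ[\CB j]\le Pj\le\|p\|_\infty J$ and $\vep\,\m(F)\le J$. By \eqref{Gbounds},
\[
j=\CJ[\CB j]+\CJ[\CT Q^+(G,G)]+\CJ[H_1]+\frac{\vep\,\m(F)}{|\pa\Omega|}\le K_1J+\CJ[H_1].
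\]
Thus $j-\tilde j\le\CJ[H_1]$. By \eqref{green} and the analogue of \eqref{santalo} on $\gamma_-$,
\begin{equation}\label{H0}
\int_{\pa\Omega}\CJ[H_0]\le\int_{\pa\Omega}(j-\tilde j)\le I,\qquad \iint\br vH_0\le CI .
\end{equation}
By \eqref{masscons}, the mass balance for $H_1$ reads
\[
I+\iint\nu H_1=\iint R(H)H+2\iint R(G)H .
\]
As $\nu\ge R(H)$, the term $\iint R(H)H_1$ is absorbed by the left-hand side. Using \eqref{Rsmall}, \eqref{Gbounds} and \eqref{H0}, we get
\[
I\le\iint R(H)H_0+2\iint R(G)H\le o(1)I+CJN .
\]
Hence $I\le CJN$. Now apply \eqref{exit} to $g=H$. For $0<r\le1$ we obtain
\begin{equation}\label{fast}
N_r:=\iint\Fi_{\{|v|\ge r/2\}}\br vH\le C_rI\le C_rJN .
\end{equation}

\noindent{\it Step 5. The remainder vanishes.}
The equation for $H$ is
\[
v\cdot\nabla_xH+(\vep+R(G))H=Q(H,H)+Q^+(G,H)+Q^+(H,G).
\]
Multiply it by $\chi(v)=(1-|v|^2/r^2)_+$ and integrate. Dropping two nonnegative terms on the left, we get
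\begin{equation}\label{test}
\iint\chi R(G)H\le\int_{\gamma_-}\chi H\dd\gamma+\iint\chi\big(Q^+(G,H)+Q^+(H,G)\big)+\iint\chi\,Q(H,H).
\end{equation}
The left-hand side is at least $cJ(N-N_r)$, by \eqref{Gbounds}. The first term on the right is at most $Cr^4I\le Cr^4JN$, by \eqref{H0}. By \eqref{c1}, the second is at most
\[
CJN\sup_u\int_{|v|\le r}|v-u|^{-\sigma}\dd v\le Cr^{3-\sigma}JN .
\]
The third equals
\[
\frac12\iint\int_{\R^3}\int_{\Sp^2}B\,H(v)H(u)\big\{\chi(v')+\chi(u')-\chi(v)-\chi(u)\big\}\dd\omega\dd u .
\]
If $|v|^2+|u|^2\le r^2$, all four speeds are at most $r$, and the bracket vanishes by conservation of energy. Otherwise one of $|v|,|u|$ exceeds $r/2$. By \eqref{Rsmall} and \eqref{fast}, the third term is therefore at most
\[
2\iint\Fi_{\{|v|\ge r/2\}}R(H)H\le o(1)N_r\le o(1)C_rJN .
\]
Dividing \eqref{test} by $J$ and using \eqref{fast} once more, we arrive at
\[
cN\le\big(Cr^4+Cr^{3-\sigma}+C_r\,o(1)\big)N .
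\]
We fix $r$ small, which is possible because $\sigma<3$, and then take $J$ small. It follows that $N=0$. Thus $F=G$, and $\|F\|\le CJ$.
\end{proof}

\subsection{Approximate solutions}
For nonnegative $z=(G,j)\in X\times L^\infty(\pa\Omega)$, define $\Phi_{\vep,\theta}(z)=(F,j')$ by
\[
F=\CB_\nu j+\CT_\nu Q^+(G,G),\qquad \nu=\vep+R(G),\qquad j'=\CJ[F]+\frac{\vep\,\m(F)}{|\pa\Omega|}.
\]
The fixed points of this map are the solutions of \eqref{approx}. By \eqref{green} and \eqref{masscons},
\begin{equation}\label{balance}
\int_{\pa\Omega}j'+\iint R(G)F=\int_{\pa\Omega}j+\iint R(G)G .
\end{equation}
We use the following seminorms of $z=(G,j)$. The last one is the norm of the space.
\begin{gather*}
q_0=0,\qquad q_1=\|j\|_1,\qquad q_2=\|j\|_1+\|G\|_1,\qquad q_3=\|j\|_\infty+\|G\|_1,\\
q_4=\|j\|_\infty+\|\varrho[G]\|_\infty,\qquad q_5=\|j\|_\infty+\|G\| .
\end{gather*}

\begin{lemma}\label{lem.comp}
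Let $z_n=(G_n,j_n)\ge0$ be bounded for $q_5$. Let $\vep_n\in[0,1]$ converge, and let $\theta_n$ converge in $L^\infty$. Assume $\vep_n+R(G_n)\ge\nu_0>0$ for $|v|\le1$. If $z_n$ is Cauchy for $q_i$, where $0\le i\le4$, then a subsequence of $(F_n,j_n')=\Phi_{\vep_n,\theta_n}(z_n)$ is Cauchy for $q_{i+1}$.
\end{lemma}

\begin{proof}
We pass to subsequences without further mention. By \eqref{t3}, $F_n$ is bounded in $X$. So we may assume that $\m(F_n)$ converges and that $j_n$ converges weakly-$*$.

\medskip
\noindent{\it Case 1. $i=0,1$.}
Let $h_n$ be either $R(G_n)$ or $Q^+(G_n,G_n)$, extended by zero for $x\notin\Omega$, and let
\[
I_n(s,x,v)=\int_0^sh_n(x-\tau v,v)\dd\tau .
\]
Fix $s$ and $N$. By Lemma \ref{lem.vcomp}, up to an error which is uniformly small in $L^2(\Omega\times\{|v|\le N\})$, $h_n$ is a finite sum $\sum_la_{n,l}(x)e_l(v)$. Here the $e_l$ are fixed bounded functions and the $a_{n,l}$ are bounded in $L^2(\Omega)$. The map $a\mapsto\int_0^sa(x-\tau v)\dd\tau$ is compact from $L^2(\Omega)$ to $L^2(\R^3\times\{|v|\le N\})$. Indeed, its Fourier multiplier $\int_0^se^{-i\tau v\cdot\xi}\dd\tau$ tends to zero in $L^2(\{|v|\le N\})$ as $|\xi|\to\infty$.

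We may therefore assume that $I_n$ converges for every rational $s$ and almost every $(x,v)$. Since $I_n$ is equi-Lipschitz in $s$, the convergence is locally uniform in $s$. For almost every $(x,v)$, it follows that $E_n(s)$ converges uniformly on $[0,\tb]$, and that $s\mapsto Q^+(G_n,G_n)(x-sv,v)$ converges weakly-$*$. Hence $E_n(\tb)$ and $\CT_{\nu_n}Q^+(G_n,G_n)$ converge almost everywhere in $\Omega\times\R^3$. Both are equi-Lipschitz along each characteristic, so they also converge almost everywhere on $\gamma_+$.

By dominated convergence, $\CT_{\nu_n}Q^+(G_n,G_n)$ and its flux converge in $L^1$. As in \eqref{Pla}, $\CJ[\CB_{\nu_n}j_n]=\int k_n(x,y)j_n(y)\dd S_y$, with kernels $k_n$ that are uniformly bounded and converge almost everywhere. So this flux also converges in $L^1$, which settles $i=0$. If $j_n$ converges in $L^1$, then so does $\CB_{\nu_n}j_n$, which settles $i=1$.

\medskip
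\noindent{\it Case 2. $i=2,3,4$.}
The difference $f=F_n-F_m$ solves $v\cdot\nabla_xf+\nu_nf=h$, where
\[
h=Q^+(G_n-G_m,G_n)+Q^+(G_m,G_n-G_m)-\{R(G_n-G_m)+\vep_n-\vep_m\}F_m .
\]
Its inflow is $(j_n-j_m)\mu_{\theta_n}+j_m(\mu_{\theta_n}-\mu_{\theta_m})$. The contribution of the last term tends to zero in $X$, by \eqref{wprop}. By \eqref{c3}, $[h]$ is uniformly bounded and
\[
[h]\le\eta+C_\eta\varrho[G_n-G_m]+C|\vep_n-\vep_m| .
\]
If $i\ge2$, then $\|[h]\|_1\to0$, so $j_n'$ is Cauchy in $L^\infty$ by \eqref{t1}; also $F_n$ is Cauchy in $L^1$ by Case 1. If $i\ge3$, then $\|\varrho[f]\|_\infty\to0$ by \eqref{t2}. If $i=4$, then $\|[h]\|_\infty\to0$, so $\|f\|\to0$ by \eqref{t3}.
\end{proof}

\begin{lemma}\label{lem.fix}
For $0<\vep\le1$, problem \eqref{approx} has a nonnegative solution satisfying \eqref{normal}.
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_{\vep,\theta}$. The last estimate of the previous proof shows that $\Phi$ is continuous for $q_5$. Fix $A'>A\big(\|\CJ[W]\|_\infty+\m(W)/|\pa\Omega|\big)$, and set
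\[
\Lambda(z)=\max\Big\{\frac{\|G\|}A,\frac{\|G\|_1}M,\frac{\|j\|_\infty}{A'}\Big\},\qquad
\CK_0=\{z\ge0:\Lambda(z)\le1\}.
\]
The set $\CK_0$ is closed, bounded and convex. Define a continuous map $\Psi:\CK_0\to\CK_0$ by
\[
\tilde\Phi(z)=\Phi(z)+\big(0,\,1-\Lambda(z)\big),\qquad
\Psi(z)=\frac{\tilde\Phi(z)}{\max\{1,\Lambda(\tilde\Phi(z))\}} .
\]
Let $\CK_{i+1}$ be the closed convex hull of $\Psi(\CK_i)$. These sets decrease, and each is invariant under $\Psi$. Total boundedness for $q_i$ is preserved under sums, multiplication by scalars in $[0,1]$, and closed convex hulls. Applying Lemma \ref{lem.comp} with $\nu_0=\vep$, we see by induction that $\CK_i$ is totally bounded for $q_i$. Thus $\CK_5$ is compact, and Schauder's theorem gives a fixed point $z=(G,j)$ of $\Psi$.

Suppose $t=\Lambda(\tilde\Phi(z))>1$. Then $\Lambda(z)=1$ and $\Phi(z)=tz$. By \eqref{balance}, $\int j+\iint R(G)G=0$. Hence $z=0$, a contradiction. Therefore $z=\tilde\Phi(z)$, that is, $F=G$ and $j=j'+1-\Lambda(z)$. Now \eqref{balance} gives $\Lambda(z)=1$. So $z=\Phi(z)$. In particular $\|j\|_\infty<A'$, and $\Lambda(z)=1$ reduces to \eqref{normal}.
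\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Part (b) is Lemma \ref{lem.harnack} with $\vep=0$. For (a), let $z_n=(F_n,j_n)$ be given by Lemma \ref{lem.fix} with $\vep=1/n$. By \eqref{normal} and Lemma \ref{lem.harnack}, $\m(F_n)\ge\min\{M,A/C_A\}$. Hence $R(F_n)\ge\nu_0>0$ for $|v|\le1$, uniformly in $n$. Since $z_n=\Phi_{1/n,\theta}(z_n)$, five applications of Lemma \ref{lem.comp} give a subsequence which converges in norm. Its limit solves \eqref{steady} and satisfies \eqref{normal}. It is positive almost everywhere, by \eqref{atten} and \eqref{lower}.\qed

\section{Exponential stability under small perturbations}

From now on $-3<\ka\le0$. By \eqref{c2}, $Q$ is a bounded bilinear map on $X$.

\subsection{Characteristics for the time-dependent problem}
Let $\nu(t,x,v)\ge0$ be bounded, and now put $E(s)=\exp\{-\int_0^s\nu(t-\tau,x-\tau v,v)\dd\tau\}$. The solution of $\pa_tf+v\cdot\nabla_xf+\nu f=h$, with initial value $f_0$ and inflow $j(t,x)\mu_\theta$, is $f=\CS f_0+\CB j+\CT h$, where
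\begin{gather*}
\CS f_0=\Fi_{\{t<\tb\}}E(t)f_0(x-tv,v),\qquad
\CB j=\Fi_{\{\tb\le t\}}E(\tb)\,j(t-\tb,\xb)\,\mu_{\theta(\xb)}(v),\\
\CT h=\int_0^{\min\{t,\tb\}}E(s)\,h(t-s,x-sv,v)\dd s .
\end{gather*}
Suppose $\nu\ge\nu_0$ for $|v|\le1$. Since $\tb\le d$ for $|v|\ge1$, we have for \emph{all} velocities
\begin{equation}\label{gap}
E(s)\le e^{\nu_0d}e^{-\nu_0s},\qquad 0\le s\le\min\{t,\tb\}.
\end{equation}

\begin{lemma}\label{lem.time}
On any time interval $(0,T)$,
\begin{align}
\|\CJ[|\CB j|]\|_\infty&\le\eta\|j\|_\infty+C_\eta\|j\|_1,\label{s1}\\
\|\CJ[|\CT h|]\|_\infty+\|\varrho[\CT h]\|_\infty&\le\eta\|[h]\|_\infty+C_\eta\|[h]\|_1 .\label{s2}
\end{align}
There is $\tau_0>0$ such that, if $T\le\tau_0$, the map $j\mapsto\CJ[\CB j]$ has norm at most $1/2$ on both $L^1$ and $L^\infty$.
\end{lemma}

\begin{proof}
Extend $j$ by zero to negative times. As in \eqref{Pla},
\[
\CJ[|\CB j|](t,x)\le C\int_{\pa\Omega}\int_{|x-y|/T}^\infty\Big|j\Big(t-\frac{|x-y|}r,y\Big)\Big|\,r^3e^{-\frac{r^2}{2\theta_+}}\dd r\dd S_y .
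\]
The norms of this operator on $L^1$ and $L^\infty$ are $O(T^2)$, which gives the last claim. The region $|x-y|<\tau$ contributes at most $C\tau^2\|j\|_\infty$. In the remaining region, the substitution $s=|x-y|/r$ gives the bound $C\tau^{-1}\|j\|_1$. This proves \eqref{s1}.

Both quantities in \eqref{s2} are bounded by
\[
\int_{\R^3}\br v^2W\int_0^{\min\{t,\tb\}}[h](t-s,x-sv)\dd s\dd v .
\]
Since $\tb\le d/|v|$, the region $|v|>N$ contributes at most $\eta\|[h]\|_\infty$ for large $N$, by \eqref{wprop}. So does the region $|v|\le N$, $s<\tau$, for small $\tau$. In the rest, the substitution $y=x-sv$ gives the bound $C\tau^{-3}\|[h]\|_1$.
\end{proof}

\subsection{Linear problem}
For $0\le G\in X$, put
\[
K_Gf=Q^+(G,f)+Q^+(f,G)-R(f)G .
\]
Let $S_{G,\theta}(t)$ be the semigroup on $X$ associated with
\begin{equation}\label{lin}
\pa_tf+v\cdot\nabla_xf+R(G)f=K_Gf,\qquad f|_{\gamma_-}=\mu_\theta\,\CJ[f];
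\end{equation}
see Lemma \ref{lem.local}. It leaves $X_0=\{f\in X:\m(f)=0\}$ invariant. In this subsection $f$ may be complex-valued. The associated eigenvalue problem is
\begin{equation}\label{eig}
\la f+v\cdot\nabla_xf+R(G)f=K_Gf,\qquad f|_{\gamma_-}=\mu_\theta\,\CJ[f],\qquad f\in X_0 .
\end{equation}

\begin{lemma}\label{lem.qc}
Assume $R(G)\ge\nu_0$ for $|v|\le1$, and let $0\le\la_0<\nu_0$. Suppose that \eqref{eig} has only the zero solution when $\re\la\ge-\la_0$. Then there are $\la_1>\la_0$ and $C$, depending on $G$ and $\theta$, such that $\|S_{G,\theta}(t)\|_{X_0\to X_0}\le Ce^{-\la_1t}$.
\end{lemma}

\begin{proof}
Write $S(t)=S_{G,\theta}(t)$ and take $\nu=R(G)$. Fix $T>0$. We consider pairs $U=(f,j)$ on $(0,T)$, with the norms
\[
|U|_\infty=\|wf\|_\infty+\|j\|_\infty,\qquad |U|_1=\|f\|_1+\|j\|_1 .
\]
Up to equivalence, these are the $L^\infty$ and $L^1$ norms of $(wf,j)$ on a space of finite measure. Define
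\[
\CU(f,j)=(g,\CJ[g]),\qquad g=\CB j+\CT K_Gf .
\]
This operator is bounded for $|\cdot|_\infty$ by \eqref{c2}. It is bounded for $|\cdot|_1$ by the mass balance, since $\|K_Gf\|_1\le3\|R(G)\|_\infty\|f\|_1$ by \eqref{masscons}.

Let $(f_i,j_i)=\CU^iU$. Call a quantity \emph{controlled} if it is at most $\eta|U|_\infty+C_\eta|U|_1$ for every $\eta>0$. By \eqref{s1}, \eqref{s2} and \eqref{c3}, the norms $\|j_i\|_\infty$, $i=1,2,3$, are controlled. By \eqref{s2} and \eqref{c3}, so is
\[
\|\varrho[f_2]\|_\infty\le C\|j_1\|_\infty+\|\varrho[\CT K_Gf_1]\|_\infty .
\]
Since $\br v\min\{T,\tb\}\le C_T$, \eqref{c3} shows that
\[
\|wf_3\|_\infty\le C\|j_2\|_\infty+C_T\|[K_Gf_2]\|_\infty
\]
is controlled as well. Thus $|\CU^3U|_\infty$ is controlled. By Lemma \ref{lem.DP}, $\CU^6$ is compact.

Now let $f(t)=S(t)f_0$, $U=(f,\CJ[f])$ and $U_0=(\CS f_0,\CJ[\CS f_0])$. Then $U=U_0+\CU U$. With $\Pi(f,j)=(\CB j+\CT K_Gf)(T)$, we obtain
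\[
S(T)f_0=(\CS f_0)(T)+\sum_{i=0}^5\Pi\,\CU^iU_0+\Pi\,\CU^6U .
\]
The last term is a compact operator applied to $f_0$. Let $0<\la<\nu_0$. By \eqref{gap}, $\CU$ is bounded, uniformly in $T$, for the norm $|e^{\la t}U|_\infty$. So is $e^{\la T}\Pi$, as a map into $X$. Also $|e^{\la t}U_0|_\infty\le C\|f_0\|$. Hence the other terms have norm at most $Ce^{-\la T}\|f_0\|$, with $C$ independent of $T$. Letting $T\to\infty$ and $\la\to\nu_0$, we see that the essential spectral radius of $S(1)$ is at most $e^{-\nu_0}$. The same holds on the invariant hyperplane $X_0$.

Suppose the spectral radius of $S(1)$ on $X_0$ were at least $e^{-\la_0}$. Then $S(1)$ would have an eigenvalue of modulus at least $e^{-\la_0}$, with a finite-dimensional eigenspace in $X_0$. This space is invariant under $S(t)$. On it $S(t)$ is a matrix exponential, because $t\mapsto S(t)f$ is continuous in $L^1$. So there would be $0\ne f\in X_0$ with $S(t)f=e^{\la t}f$ and $\re\la\ge-\la_0$. Such an $f$ solves \eqref{eig}, contrary to the assumption. The spectral radius formula now gives the claim.
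\end{proof}

We verify the assumption of this lemma in two cases. In the first, $\theta$ is arbitrary.

\begin{lemma}\label{lem.small}
For every $L\ge1$ there is $M_2\in(0,1]$, independent of $\theta$, with the following property. If $0<M\le M_2$, $\|G\|\le LM$, and $R(G)\ge M/L$ for $|v|\le1$, then \eqref{eig} has only the zero solution when $\re\la\ge-M/(2L)$.
\end{lemma}

\begin{proof}
Constants may depend on $L$. Let $j=\CJ[f]$ and $\la'=\max\{\re\la,0\}+i\im\la$, so that $|\la'-\la|\le M$. Then
\[
f=\CB_{\la'}j+g,\qquad g=\CT_{\la'}\big((\la'-\la)f-R(G)f+K_Gf\big).
\]
By \eqref{c2}, $w|g|\le CM\|f\|/|v|$. Hence $\CJ[|g|]$ and $\varrho[g]$ are at most $CM\|f\|$. Since $j-P_{\la'}j=\CJ[g]$ and $\m(\CB_{\la'}j)=-\m(g)$, estimate \eqref{resolv} gives
\[
\|j\|_\infty\le CM\|f\|,\qquad\text{and hence}\qquad\|\varrho[f]\|_\infty\le CM\|f\| .
\]
Now apply \eqref{t3} with $\nu=\la+R(G)$ and $\nu_0=M/(2L)$. By \eqref{c3},
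\[
\|f\|\le C\|j\|_\infty+\frac CM\|[K_Gf]\|_\infty\le C\big(M+\eta+C_\eta M\big)\|f\| .
\]
Taking $\eta$, and then $M_2$, small gives $f=0$.
\end{proof}

\begin{lemma}\label{lem.iso}
Let $\theta\equiv\theta_0$ and $G=\mu_{M,\theta_0}$ with $M>0$. Then \eqref{eig} has only the zero solution when $\re\la\ge0$.
\end{lemma}

\begin{proof}
Write $\mu=\mu_{\theta_0}$ and $j=\CJ[f]$. Choose $a'\ge0$ with $\frac1{4\theta_0}<a+a'<\frac1{2\theta_0}$, and let $w_N=w\,e^{a'\min\{|v|^2,N\}}$. The mild formulation and the last statement of Lemma \ref{lem.coll} give
\[
w_N|f|\le C\|j\|_\infty+\frac C{|v|}\|w_Nf\|_\infty,
\]
with $C$ independent of $N$. We use this for $|v|\ge2C$; for $|v|<2C$, the ratio $w_N/w$ is bounded uniformly in $N$. Thus $\|w_Nf\|_\infty$ is bounded uniformly in $N$. It follows that $|f|^2/\mu$ has Gaussian decay.

We may therefore multiply \eqref{eig} by $\bar f/\mu$, integrate, and take real parts. With $\varphi=f/\mu$ and some $c>0$, this gives
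\begin{multline*}
\re\la\iint\frac{|f|^2}\mu+\frac12\int_{\pa\Omega}\Big(\CJ\Big[\frac{|f|^2}\mu\Big]-|j|^2\Big)\\
+c\iint\int_{\R^3}\int_{\Sp^2}B\,\mu(v)\mu(u)\,|\varphi(v')+\varphi(u')-\varphi(v)-\varphi(u)|^2\dd\omega\dd u=0 .
\end{multline*}
The second term is nonnegative by the Cauchy--Schwarz inequality. So the third vanishes, which implies $R(G)f=K_Gf$. Hence $f=\CB_\la j$, $j=P_\la j$ and $\m(\CB_\la j)=0$. By \eqref{resolv}, $j=0$, and so $f=0$.
\end{proof}

\begin{lemma}\label{lem.limit}
Let $\theta_n\to\theta_0$ in $L^\infty$, with $\theta_0$ constant. Let $F_n$ be steady solutions for $\theta_n$, with $\|F_n\|\le A$ and $\m(F_n)\to M>0$. Then $F_n\to\mu_{M,\theta_0}$ in $X$.
\end{lemma}

\begin{proof}
By \eqref{harnack} and Lemma \ref{lem.comp}, the sequence is relatively compact in $X$. Any limit $F$ is a steady solution for $\theta_0$ of mass $M$. It decays faster than any power of $|v|$. This is clear if $w$ has an exponential factor. Otherwise, \eqref{c2} and $\tb\le d/|v|$ improve a bound $F\le C\br v^{-\beta}$ to $F\le C\br v^{-\beta-1}$, and we iterate.

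Put $\mu=\mu_{\theta_0}$ and $j=\CJ[F]$. By \eqref{atten} and \eqref{lower}, $|\log(F/\mu)|\le C(|v|^2+|v|^{-1})$. This justifies multiplying \eqref{steady} by $\log(F/\mu)$ and integrating, which gives
\begin{multline*}
\int_{\pa\Omega}\Big(\CJ\Big[F\log\frac F\mu\Big]-j\log j\Big)\\
+\frac14\iint\int_{\R^3}\int_{\Sp^2}B\,\{F(v')F(u')-F(v)F(u)\}\log\frac{F(v')F(u')}{F(v)F(u)}\dd\omega\dd u=0 .
\end{multline*}
Both terms are nonnegative, the first by Jensen's inequality. Hence $Q(F,F)=0$, so $F=\CB_0j$ and $j=Pj$. By \eqref{osc}, $j$ is constant. Thus $F=\mu_{M,\theta_0}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Let $F,\tilde F$ be steady solutions, possibly equal, with the same mass $M>0$ and with amplitudes at most $A$. Put $G=(F+\tilde F)/2$. By \eqref{harnack}, $\|G\|\le C_AM$, and $R(G)\ge M/C_A$ for $|v|\le1$.

\medskip
\noindent{\it Step 1. Linear decay.}
Take $M_2$ from Lemma \ref{lem.small} with $L=C_A$, and decrease it so that $M_2<\min\{M_1,A/C_A\}$. If $M\le M_2$, Lemmas \ref{lem.small} and \ref{lem.qc} show that $S_{G,\theta}$ decays on $X_0$ with rate $M/(2C_A)$.

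We claim that there is an integer $n$ such that, whenever $M_2\le M\le M_1$ and $\delta\le1/n$,
\begin{equation}\label{claim}
\|F\|<A,\qquad\|S_{G,\theta}(t)\|_{X_0\to X_0}\le ne^{-t/n}\quad\text{for all }t\ge0 .
\end{equation}
Otherwise we have counterexamples $\theta_n,F_n,\tilde F_n$ for every $n$. Along a subsequence, $\theta_n$ tends to a constant $\theta_0$ and the masses tend to some $M\in[M_2,M_1]$. By Lemma \ref{lem.limit}, $F_n$ and $G_n$ tend in $X$ to $\mu_{M,\theta_0}$, whose norm is less than $A$. By Lemmas \ref{lem.iso} and \ref{lem.qc}, the limiting semigroup has norm at most $1/4$ on $X_0$ at some time $T$. By Lemma \ref{lem.local}, for large $n$ the semigroups $S_{G_n,\theta_n}$ are uniformly bounded on $[0,T]$ and have norm at most $1/2$ on $X_0$ at time $T$. Thus \eqref{claim} holds for large $n$, a contradiction.

Set $\delta_0=M_2/n$ and $c_0=\min\{1/(2C_A),1/(nM_1)\}$. Under \eqref{product}, either $M\le M_2$ or $\delta\le1/n$. In both cases,
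\begin{equation}\label{lindecay}
\|S_{G,\theta}(t)\|_{X_0\to X_0}\le C_*e^{-c_0Mt}.
\end{equation}
For $M\ge M_2$ we may take $C_*=n$. Since $M_2$ can be decreased at will, this gives the uniformity stated in the theorem.

\medskip
\noindent{\it Step 2. Existence and uniqueness.}
The difference $F-\tilde F\in X_0$ is a time-independent solution of \eqref{lin}. By \eqref{lindecay}, it vanishes. For existence, let $F_*$ satisfy \eqref{normal}. If $\|F_*\|=A$, then \eqref{harnack} gives $M_2<\m(F_*)\le M\le M_1$. Hence $\delta\le1/n$, and \eqref{claim} gives $\|F_*\|<A$, a contradiction. Therefore $\m(F_*)=M$.

\medskip
\noindent{\it Step 3. Nonlinear stability.}
Let $S=S_{F_*,\theta}$ and $\la=c_0M$. For a solution $F(t)$ of \eqref{BE}, \eqref{BC}, the equation for $f=F-F_*$ is
\[
f(t)=S(t)f_0+\int_0^tS(t-s)Q(f,f)(s)\dd s,
\]
and $Q$ takes its values in $X_0$. Put $Y(f)=\sup_{t\ge0}e^{\la t}\|f(t)\|$. By \eqref{lindecay} and \eqref{c2},
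\[
Y(Sf_0)\le C_*\|f_0\|,\qquad Y\Big(\int_0^tS(t-s)Q(f,g)(s)\dd s\Big)\le\frac{CC_*}\la Y(f)Y(g).
\]
For small $\|f_0\|$, the contraction principle gives a global solution with $Y(f)\le2C_*\|f_0\|$. By Lemma \ref{lem.local}, $F_*+f$ is nonnegative.\qed

\section{Exponential stability under large perturbations}

Let $F_*$ be as in Theorem \ref{thm3}. By \eqref{harnack}, $R(F_*)\ge2\nu_0$ for $|v|\le1$, with some $\nu_0>0$. Constants in this section may depend on $\|F_*\|$ and $\nu_0$. Let $F\ge0$ be a solution, and put $f=F-F_*$ and $j=\CJ[f]$. We keep the full collision frequency on the left-hand side, so that
\begin{equation}\label{mild}
f=\CS f_0+\CB j+\CT h,\qquad \nu=R(F)\ge0,\qquad h=Q^+(f,f)+K_{F_*}f .
\end{equation}
Given $\bar A$ and $T$, we assume a priori that, for some $T'\le T$,
\begin{equation}\label{apriori}
\|f_0\|\le A_1,\qquad\sup_{0\le t\le T'}\|f(t)\|\le\bar A .
\end{equation}
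All estimates below hold on $[0,T']$. The symbol $o(1)$ denotes a quantity which tends to zero with $\|f_0\|_1$, uniformly in $f$ and $T'$, when $A_1$, $\bar A$ and $T$ are fixed.

\subsection{$L^1$ estimate}

\begin{lemma}\label{lem.L1}
Under \eqref{apriori},
\begin{equation}\label{avg}
\|j-\CJ[\CS f_0]\|_\infty+\|\varrho[\CT h]\|_\infty=o(1).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{masscons} and \eqref{c2}, $\|h(t)\|_1\le C(1+\bar A)\|f(t)\|_1$. We have $\nu\ge0$, and the inflow of $|f|$ does not exceed its outflow. Hence
\[
\|f(t)\|_1\le\|f_0\|_1+\int_0^t\|h(s)\|_1\dd s .
\]
By Gronwall's inequality, $\|f(t)\|_1\le e^{C(1+\bar A)T}\|f_0\|_1$. On each interval $(t,t+\tau_0)$, Lemma \ref{lem.time} gives $\|j\|_1\le2\|f(t)\|_1+2\|h\|_1$. Thus $j$ is bounded, and it is $o(1)$ in $L^1$. By \eqref{c3}, the same is true of $[h]$. Now \eqref{avg} follows from \eqref{mild}, \eqref{s1} and \eqref{s2}.
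\end{proof}

\subsection{$L^\infty$ estimate}

\begin{lemma}\label{lem.Linf}
There is a bounded nonincreasing function $\Theta(t)$, tending to $0$ as $t\to\infty$, which depends on $A_1$ but not on $\bar A$ or $T$, such that under \eqref{apriori}
\[
\|f(t)\|\le\Theta(t)+o(1).
\]
\end{lemma}

\begin{proof}
We write $\Theta$ for any function with these properties, and we assume $\|f_0\|_1$ small. Split $f=f_1+f_2$, with $f_1=\CS f_0+\CB j$ and $f_2=\CT h$.

Since $\tb\le d/|v|$, we have $|\CS f_0|\le A_1W\Fi_{\{|v|\le d/t\}}$. By \eqref{avg},
\begin{equation}\label{jdecay}
|j(t)|\le\Theta(t)+o(1).
\end{equation}
In $\CB j$, either $\tb\le t/2$ or $|v|\le2d/t$. Hence
\[
\|f_1(t)\|\le C_{A_1},\qquad\varrho[f_1](t)\le\Theta(t)+o(1).
\]
For the other part we have $\|f_2(t)\|\le\bar A+C_{A_1}$, and $\varrho[f_2]=o(1)$ by \eqref{avg}.

Insert this splitting into $h$ and $R(f)$. By \eqref{c3}, every term containing $f_2$ is $o(1)$. The other terms do not involve $\bar A$, and \eqref{c3} gives
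\begin{equation}\label{hdecay}
[h](t)+\frac{|R(f)(t)|}{\br v}\le\Theta(t)+o(1).
\end{equation}
In particular there is $t_0$, independent of $\bar A$ and $T$, such that $\nu\ge\nu_0$ for $|v|\le1$ and $t\ge t_0$. As $\nu\ge0$ at all times, we get, as in \eqref{gap},
\[
E(s)\le e^{\nu_0(d+t_0)}e^{-\nu_0s},\qquad0\le s\le\min\{t,\tb\}.
\]
Also $\br v\int_0^{\tb}e^{-\nu_0s/2}\dd s\le C$. Inserting \eqref{jdecay} and \eqref{hdecay} into \eqref{mild}, we obtain
\[
\|f(t)\|\le C_{A_1}e^{-\nu_0t}+C_{A_1}\sup_{0\le s\le t}e^{-\nu_0s/2}\Theta(t-s)+o(1).
\]
The right-hand side has the required form.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Let $\vep_0,C_0$ be as in \eqref{decay}. We may assume $\|f_0\|>\vep_0$. Put $A_2=\max\{A_1,\Theta(0)+1\}$. By Lemma \ref{lem.local}, there are $\tau_1$ and $\bar A$ such that nonnegative data within distance $A_2$ of $F_*$ generate a solution on a time interval of length $\tau_1$, with $\|f\|\le\bar A$. Choose $T$ with $\Theta(T)\le\vep_0/2$. Finally choose $\vep_1$ so that the term $o(1)$ in Lemma \ref{lem.Linf} is at most $\min\{1,\vep_0/2\}$.

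If \eqref{apriori} holds up to a time $T'\le T$, then $\|f(T')\|\le A_2$ by Lemma \ref{lem.Linf}. So the solution extends, and \eqref{apriori} holds up to $\min\{T'+\tau_1,T\}$. After finitely many steps we reach $T$, and $\|f(T)\|\le\vep_0$. Mass is conserved, so \eqref{decay} applies from time $T$ on. Since $\|f_0\|>\vep_0$, the theorem follows with $C_1=e^{\la T}\max\{\bar A/\vep_0,C_0\}$.\qed

\subsection{Optimality of the rate}

\begin{proposition}\label{prop.sharp}
If a steady solution $F_*\ne0$ is stable with rate $\la$, then $\la\le\|R(F_*)\|_\infty$. In particular $\la\le CC_A\,\m(F_*)$ if $\|F_*\|\le A$.
\end{proposition}

\begin{proof}
Let $f_0=\frac{\vep_0}2W\Fi_{\{|v|\le r\}}-c_rF_*$, where $c_r$ is chosen so that $\m(f_0)=0$. Fix $T$ and let $r\to0$. Then $c_r\to0$, so that $F_*+f_0\ge0$ for small $r$. Moreover $\|f_0\|\to\vep_0/2$ and $\|f_0\|_1\to0$. Assumption \eqref{apriori} holds by \eqref{decay}.

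The functions $\CJ[\CS f_0]$ and $\varrho[\CS f_0]$ tend to zero uniformly. By \eqref{avg}, so do $j$ and $\varrho[f]$. By \eqref{c3}, so do $[h]$ and $R(f)/\br v$. For $|v|\le r$ and $\operatorname{dist}(x,\pa\Omega)>rT$, formula \eqref{mild} therefore gives
\[
wf(T,x,v)\ge\frac{\vep_0}2e^{-T\|R(F_*)\|_\infty}-o(1).
\]
Comparing with \eqref{decay}, we find $e^{-T\|R(F_*)\|_\infty}\le C_0e^{-\la T}$ for every $T$. This proves the first claim. The second follows from \eqref{c2} and \eqref{harnack}.
\end{proof}

\section{Appendix}

\subsection{A compactness lemma}
The following is a form of the Dunford--Pettis property of $L^\infty$.

\begin{lemma}\label{lem.DP}
Let $\CV$ be a linear operator on $L^\infty$ of a finite measure space. Suppose that $\|\CV u\|_\infty\le\eta\|u\|_\infty+C_\eta\|u\|_1$ for every $\eta>0$. Then $\CV^2$ is compact.
\end{lemma}

\begin{proof}
Let $u_n$ be bounded. Passing to a subsequence and subtracting a weak $L^2$ limit, we may assume that $u_n\to0$ weakly-$*$. Let $\ell\in(L^\infty)^*$. By the hypothesis, $D\mapsto\ell(\CV\Fi_D)$ is an absolutely continuous measure. So $\ell\circ\CV$ is given by an $L^1$ density, and $\ell(\CV u_n)\to0$. Thus $\CV u_n\to0$ weakly in $L^\infty$.

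Identify $L^\infty$ with the continuous functions on its Gelfand spectrum. There $\CV u_n\to0$ pointwise and boundedly. By dominated convergence, $\|\CV u_n\|_1\to0$. The hypothesis then gives $\|\CV^2u_n\|_\infty\to0$.
\end{proof}

\subsection{Local-in-time existence}

\begin{lemma}\label{lem.local}
Let $-3<\ka\le0$.
\begin{itemize}
\item[(a)] For $0\le G\in X$, problem \eqref{lin} defines a mass-conserving semigroup $S_{G,\theta}(t)$ on $X$. It extends to a strongly continuous semigroup on $L^1$. For bounded $t$ and $\|G\|$, it is bounded on $X$ and is a Lipschitz function of $(G,\theta)\in X\times L^\infty$ in operator norm.
\item[(b)] For $0\le F_0\in X$, problem \eqref{BE}, \eqref{BC} has a solution on $[0,c/(1+\|F_0\|)]$ with $\|F(t)\|\le C\|F_0\|$. It is nonnegative, conserves mass, and is unique among solutions bounded in $X$.
\end{itemize}
\end{lemma}

\begin{proof}
For a constant $\nu\ge0$, consider on $(0,\tau)$, $\tau\le\tau_0$, the problem
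\[
\pa_tf+v\cdot\nabla_xf+\nu f=h,\qquad f|_{\gamma_-}=\mu_\theta\,\CJ[f]+g,\qquad f|_{t=0}=f_0 .
\]
The flux $j=\CJ[f]$ satisfies $j=\CJ[\CB j]+j_0$, where $j_0$ is determined by $f_0,h,g$. By Lemma \ref{lem.time}, this equation is solved by a Neumann series. So there is a unique bounded solution. It is nonnegative when the data are, and
\begin{equation}\label{loc}
\sup_{t\le\tau}\|f(t)\|\le C\Big(\|f_0\|+\|wg\|_\infty+\tau\sup_{t\le\tau}\|h(t)\|\Big).
\end{equation}
The same construction works in $L^1$. When $\nu$, $h$ and $g$ vanish, it gives a strongly continuous semigroup of contractions which conserves mass.

The operator $K_G-R(G)$ is bounded on $X$ and on $L^1$, and its range consists of functions of zero mass. Picard iteration therefore gives the semigroup in (a). Duhamel's formula holds as a Bochner integral in $L^1$. It may be estimated in $X$, because the closed balls of $X$ are closed in $L^1$. For the Lipschitz dependence, apply \eqref{loc} to the difference of two solutions $f,\bar f$, with $g=(\mu_\theta-\mu_{\bar\theta})\CJ[\bar f]$, and use \eqref{wprop} and \eqref{c2}.

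For (b), take $\nu=C'\|F_0\|$, $g=0$ and $h=Q^+(F,F)+(\nu-R(F))F$. Consider the set of $F\ge0$ with $\sup_{t\le\tau}\|F(t)\|\le2C\|F_0\|$. On this set $h\ge0$, if $C'$ is large. By \eqref{loc} and \eqref{c2}, the map $F\mapsto f$ is a contraction of this set when $\tau\le c/(1+\|F_0\|)$. Uniqueness follows from \eqref{loc}, and conservation of mass from \eqref{masscons}.
\end{proof}

\end{document}
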